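\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\Hrm}{\mathrm{H}}
\newcommand{\aker}{\mathrm{Aker}}
\newcommand{\Ccl}{\mathcal{C}}
\newcommand{\sm}{\smallsetminus}

\title{Quasi-fibred Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wall's conjecture on three-dimensional Poincar\'e duality groups for all groups admitting an unbounded quasimorphism whose approximate kernel is approximately finitely generated. We deduce that a three-dimensional Poincar\'e duality group is the fundamental group of a closed aspherical $3$-manifold if and only if it virtually admits such a quasimorphism.
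\end{abstract}

\maketitle

\section{Introduction}

Wall's conjecture predicts that every three-dimensional Poincar\'e duality group over $\Z$, or \emph{$\PD_3$ group}, is the fundamental group of a closed aspherical $3$-manifold; see \cite{Wal04}. One known case is the following algebraic form of Stallings's fibration theorem \cite{Sta62}.

\begin{thm}[\cite{EM80,EL83,HK07}]\label{classical}
If a $\PD_3$ group $G$ maps onto $\Z$ with finitely generated kernel, then $G$ is the fundamental group of a closed surface bundle over the circle.
\end{thm}

This says nothing about groups with finite abelianisation. Nor does it characterise $3$-manifold groups up to finite index, since $\widetilde{\mathrm{SL}}_2$-manifolds and some graph manifolds do not virtually fibre \cite{LW97}.

Heuer--Kielak \cite{HK22} showed that the theory of algebraic fibring survives when homomorphisms are replaced by quasimorphisms, and kernels by approximate kernels. We say that a non-zero homogeneous quasimorphism is a \emph{quasi-fibring} if its coarse level sets are coarsely connected. For a quasimorphism $\phi$ of positive defect, they proved that this holds exactly when $\pm\phi$ lie in their quasi-BNS invariant. One may then ask whether a $\PD_3$ group with a quasi-fibring is a $3$-manifold group.

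There has been progress in two directions. Calegari--Loukidou \cite{CL24,CL26}, who call quasi-fibrings \emph{uniform quasimorphisms}, related them to pseudo-Anosov flows on hyperbolic $3$-manifolds and to sphere-filling curves called CaTherine wheels. They showed that a hyperbolic group with $2$-sphere boundary and an equivariant CaTherine wheel is virtually a $3$-manifold group. Heim--Thomas \cite{HT26} studied general quasi-fibred $\PD_3$ groups. Torus and Klein bottle bundles aside, they proved that the approximate kernel is coarsely equivalent to $\HH^2$ and that the group is quasi-isometric to a Riemannian $\R^3$. This leaves open whether the group acts on a $3$-manifold. We show that it does.

\begin{thm}\label{main}
Let $G$ be a $\PD_3$ group.
\begin{enumerate}
\item\label{main wall} If $G$ admits a quasi-fibring, then $G$ is the fundamental group of a closed aspherical $3$-manifold.
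\item\label{main iff} The group $G$ is the fundamental group of a closed aspherical $3$-manifold if and only if some finite-index subgroup of $G$ admits a quasi-fibring.
\end{enumerate}
\end{thm}

By geometrisation, a quasi-fibred $\PD_3$ group is therefore residually finite, and it either contains $\Z^2$ or is a uniform lattice in $\mathrm{Isom}(\HH^3)$. We do not assume that $G$ is hyperbolic, and we use no form of Cannon's conjecture. We do not prove Wall's conjecture in full: by \eqref{main iff}, it is equivalent to the statement that all $\PD_3$ groups virtually quasi-fibre.

The proof follows the principle of \cite{HK22} and treats the approximate kernel as if it were a normal subgroup. By the theorem of Heim--Thomas it has a circle at infinity. The whole of $G$ acts on this circle, and we prove a Nielsen--Thurston classification for the action. Each resulting piece acts on a surface. A mapping torus construction for quasimorphisms (Proposition~\ref{suspension}) then supplies the third dimension.

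Several ingredients have earlier models. Thurston \cite{Thu97}, Calegari \cite{Cal00} and Fenley \cite{Fen02} extracted invariant laminations from the distortion of the universal circle of a foliated $3$-manifold. Collapsing two laminations to obtain a surface is the method of Casson--Bleiler \cite{CB88}. Other constructions of $3$-manifolds from actions on circles and planes appear in \cite{BJK22,BFM25}.

\section{Approximate kernels and their actions}

\subsection{Quasi-fibrings}
Throughout, $G$ is a finitely generated group with a left-invariant word metric, and $\phi\colon G\to\R$ is a non-zero homogeneous quasimorphism of defect $D$. Thus $|\phi(gh)-\phi(g)-\phi(h)|\leqslant D$ and $\phi(g^n)=n\phi(g)$. Such a map is invariant under conjugation and is a homomorphism on abelian subgroups \cite{Cal09}. For $H\leqslant G$ we write
\[
H[R]=\{h\in H : |\phi(h)|\leqslant R\}.
\]
Suppose that $c\in H$ satisfies $\phi(c)>0$, and put $A=H[\phi(c)+D]$. Every $h\in H$ can be written as $ac^n$, with $a\in A$ and $|n|$ bounded in terms of $|\phi(h)|$. Hence
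\begin{equation}\label{slabs}
\text{for every $R$ there is a finite $F\subseteq H$ with }H[R]\subseteq AF.
\end{equation}
In particular, for large $R$ the sets $G[R]$ are at finite Hausdorff distance from one another. When $D>0$ they are also at finite Hausdorff distance from the approximate kernel $\aker(\phi)=G[2D]$ of \cite{HK22}, since we may take $c$ to be a commutator with $0<\phi(c)\leqslant D$.

\begin{dfn}
We call $\phi$ a \emph{quasi-fibring} if $G[R]$ is coarsely connected for all large $R$.
\end{dfn}

When $D>0$, this says that $\aker(\phi)$ is approximately finitely generated. Our starting point is the following result.

\begin{thm}[Heim--Thomas \cite{HT26}]\label{HT}
Let $G$ be a $\PD_3$ group with a quasi-fibring $\phi$ of positive defect. Then either $G$ is the fundamental group of a torus or Klein bottle bundle over the circle, or $\aker(\phi)$ is coarsely equivalent to $\HH^2$.
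\end{thm}

\subsection{Suspensions}

\begin{dfn}
Let $H\leqslant G$ act on a locally compact, second countable Hausdorff space $Y$. The action is \emph{approximately proper} if $\{h\in H[R] : hC\cap C\neq\emptyset\}$ is finite for every $R$ and every compact $C\subseteq Y$. It is \emph{approximately cocompact} if there exist $R$ and a compact $C\subseteq Y$ such that, for all $y\in Y$ and $t\in\R$, some $h\in H$ satisfies $hy\in C$ and $|\phi(h)-t|\leqslant R$.
\end{dfn}

If $\phi(c)>0$ for some $c\in H$, it suffices to check the last condition for $t=0$, since we can apply it to the points $c^ny$.

\begin{prop}\label{suspension}
Suppose that $\phi|_H\neq0$ and that $H$ acts approximately properly on $Y$. Then $H$ has a properly discontinuous action on $Y\times\R$ of the form
\[
h(y,s)=(hy,\,s+\kappa(h,y)),
\]
with $\kappa$ continuous. If the action on $Y$ is approximately cocompact, then the action on $Y\times\R$ is cocompact.
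\end{prop}

\begin{proof}
Take $c$ and $A=A^{-1}$ as above. We first construct a continuous function $\beta\colon Y\to[0,\infty)$ such that
\begin{enumerate}
\item[(a)] for every $y\in Y$ there is $a\in A$ with $\beta(ay)\geqslant1$;
\item[(b)] for every $R$ and every compact $C$, the function $\beta$ vanishes on $kC$ for all but finitely many $k\in H[R]$.
\end{enumerate}
Pick a finite set $F\ni1$ with $AA\subseteq AF$, and a compact exhaustion $(C_i)$ of $Y$ with $FC_i\subseteq\operatorname{int}C_{i+1}$ and $C_i=\emptyset$ for $i\leqslant0$. The sets $AC_i$ are closed by approximate properness. So there are compactly supported continuous functions $\beta_i\geqslant0$ which equal $1$ on $C_i\sm A\operatorname{int}C_{i-2}$ and vanish on $AC_{i-3}$. Put $\beta=\sum\beta_i$.

By \eqref{slabs}, each set $H[R]C$ lies in some $AC_j$, where only finitely many $\beta_i$ are non-zero. This gives continuity and (b). Given $y$, let $i$ be minimal with $y\in AC_i$, and pick $a\in A$ with $ay\in C_i$. Then $ay\notin AC_{i-2}$, because $AAC_{i-2}\subseteq AC_{i-1}$. This gives (a).

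Let $\sigma\colon H\to\{0,1\}$ be the indicator function of $\{\phi>0\}$, and set
\[
\kappa(h,y)=\sum_{k\in H}\beta(ky)\big(\sigma(k)-\sigma(kh^{-1})\big).
\]
Only elements with $|\phi(k)|\leqslant|\phi(h)|+D$ contribute, so the sum is locally finite by (b). Reindexing gives
\[
\kappa(g,hy)=\sum_{k\in H}\beta(ky)\big(\sigma(kh^{-1})-\sigma(kh^{-1}g^{-1})\big).
\]
Hence $\kappa(gh,y)=\kappa(g,hy)+\kappa(h,y)$, and we have an action.

If $\phi(h)\geqslant D$, then no term of $\kappa(h,y)$ is negative, and every $k$ with $0<\phi(k)\leqslant\phi(h)-D$ contributes $\beta(ky)$. Applying (a) to the points $c^ny$, we see that every interval of some fixed length contains a value $\phi(k)$ with $\beta(ky)\geqslant1$. So $\kappa(h,y)\to\infty$ as $\phi(h)\to\infty$, uniformly in $y$. Since $\kappa(h,y)=-\kappa(h^{-1},hy)$, the same holds with $-\infty$. Thus $\phi$ is bounded on the elements that fail to move a given compact subset of $Y\times\R$ off itself. By approximate properness there are finitely many of them.

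Finally, suppose that the action on $Y$ is approximately cocompact. Given $(y,s)$, choose $h_n$ for $n\in\Z$ with $h_ny\in C$ and $|\phi(h_n)-n|\leqslant R$. The elements $h_{n+1}h_n^{-1}$ lie in a finite set independent of $y$. The sequence $s+\kappa(h_n,y)$ therefore has uniformly bounded increments. As it tends to $\pm\infty$ when $n\to\pm\infty$, it visits a fixed compact interval.
\end{proof}

\subsection{The circle at infinity}
Let $S^1=\partial\HH^2$. For $K\subseteq S^1$, let $T(K)$ be the space of ordered triples of distinct points of $K$, and put $T=T(S^1)$.

\begin{prop}\label{circle}
Suppose that $G[R]$ is coarsely equivalent to $\HH^2$ for large $R$. Then $G$ acts on $S^1$ so that each $G[R]$ acts by uniformly quasi-M\"obius homeomorphisms, and the action on $T$ is approximately proper and approximately cocompact.
\end{prop}

For hyperbolic $G$, an action on the circle is constructed in \cite{HT26}.

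\begin{proof}
Retract $G$ onto $A$ by right multiplication with powers of $c$, and compose with a coarse equivalence $A\to\HH^2$. We obtain a map $p\colon G\to\HH^2$ which restricts to a coarse equivalence on every $G[R]\supseteq A$. Let $q\colon\HH^2\to A$ be a coarse inverse, and put $F_g(x)=p(gq(x))$.

Left multiplication is an isometry of $G$. So for $g,h\in G[R]$ the map $F_g$ is a coarse equivalence of $\HH^2$, hence a quasi-isometry, and $F_g(p(h))$ is at bounded distance from $p(gh)$. All constants here depend only on $R$. It follows that $F_gF_h$ is at bounded distance from $F_{gh}$. The boundary maps thus define an action in which $G[R]$ is uniformly quasi-M\"obius.

The map $T\to\HH^2$ taking a triple to the centre of its ideal triangle is proper. By the Morse lemma it intertwines $g$ and $F_g$ up to an error that is uniform on $G[R]$. The remaining claims follow, since $p|_{G[R]}$ is proper, and is coarsely onto for large $R$.
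\end{proof}

A \emph{chord} is a geodesic line in $\HH^2$, which we identify with its pair of endpoints. We write $d$ for the distance between chords. We use two standard properties of a uniformly quasi-M\"obius sequence $(a_n)$.
\begin{enumerate}
\item[(Q1)] For disjoint chords $\alpha_n,\beta_n$, the distance $d(\alpha_n,\beta_n)$ tends to $0$, respectively $\infty$, if and only if $d(a_n\alpha_n,a_n\beta_n)$ does.
\item[(Q2)] If $m_n$ are M\"obius maps and the maps $a_nm_n$ send some triple into a compact subset of $T$, then they subconverge uniformly to a homeomorphism.
\end{enumerate}

\begin{lemma}\label{zoom}
In the setting of Proposition~\ref{circle}, let $H\leqslant G$ preserve a closed set $K\subseteq S^1$ and act approximately cocompactly on $T(K)$. Let $(x,x_n,y)\in T(K)$ with $x_n\to x$. After passing to a subsequence, there are $a_n\in H$ such that $a_n(x,x_n,y)$ converges to a triple $(x',x'',y')\in T(K)$, and $a_n\to y'$ locally uniformly on $S^1\sm\{x\}$. In particular, $a_n\ell\to\{x',y'\}$ for every chord $\ell$ ending at $x$.
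\end{lemma}

\begin{proof}
Choose $a_n\in H[R]$ taking the triples into a compact set. Use a M\"obius coordinate with $x=0$ and $y=\infty$. By (Q2), the maps $\eta_n(z)=a_n(x_nz)$ subconverge uniformly to a homeomorphism $\eta$. Then $a_n(z)=\eta_n(z/x_n)\to\eta(\infty)$, locally uniformly for $z\neq0$.
\end{proof}

\section{Invariant laminations}\label{sec laminations}

From now until Subsection~\ref{sec proof}, we assume that $G$ is a $\PD_3$ group acting on $S^1$ as in Proposition~\ref{circle} and preserving the orientation. In particular, $G$ is torsion-free.

By Proposition~\ref{suspension}, $G$ acts properly discontinuously and cocompactly on a component of $T\times\R$. This is a manifold with cyclic fundamental group, so $G$ is finitely presented. Also, $\phi$ is proper on the stabiliser of a triple. Such a stabiliser is therefore trivial or infinite cyclic, and $\phi$ is non-zero on its non-trivial elements.

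A \emph{lamination} is a closed set of pairwise disjoint chords, called its \emph{leaves}. It is \emph{discrete} if every compact subset of $\HH^2$ meets only finitely many leaves. A \emph{gap} is a component $\Omega$ of the complement of the leaves in $\HH^2$. Its closure is the convex hull of its ideal boundary $\partial\Omega\subseteq S^1$. Its \emph{sides} are the leaves spanning the components of $S^1\sm\partial\Omega$. Since gaps are disjoint and every ideal triangle contains a disc of fixed radius about its centre, we have the following.
\begin{enumerate}
\item[(F)] A compact subset of $T$ meets $T(\partial\Omega)$ for only finitely many gaps $\Omega$. A compact subset of $\HH^2$ meets only finitely many sides of a given gap.
\end{enumerate}

\subsection{Cutting along tori}
For a chord $b$, let $G_b$ be the subgroup of $G$ fixing both of its endpoints.

\begin{lemma}\label{discrete}
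Let $\Ccl$ be a non-empty $G$-invariant discrete lamination.
\begin{enumerate}
\item There are finitely many orbits of leaves, and no two leaves share an endpoint.
\item For every gap $\Omega$, the set $\partial\Omega$ is a Cantor set, and the stabiliser of $\Omega$ acts approximately cocompactly on $T(\partial\Omega)$.
\item Let $b=\{x,y\}$ be a leaf and let $U$ be a component of $S^1\sm\{x,y\}$. Then $G_b\cong\Z^2$ acts approximately cocompactly on $U$, and some $u\in G_b$ has no fixed point in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ and $C$ witness approximate cocompactness on $T$.

(1) Every chord has a translate meeting a fixed compact set, so there are finitely many orbits. A convergent sequence of leaves is eventually constant, so Lemma~\ref{zoom} rules out common endpoints.

(2) By (1), the set $\partial\Omega$ has no isolated points. If it had an interior point, Lemma~\ref{zoom} at that point would give translates of $\Omega$ containing any prescribed compact subset of $\HH^2$. This is impossible, as $\Ccl\neq\emptyset$.

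By (F), only finitely many translates $g_1\Omega,\dots,g_m\Omega$ have a triple of ideal points in $C$. Given $\theta\in T(\partial\Omega)$ and $t\in\R$, choose $g$ with $g\theta\in C$ and $|\phi(g)-t|\leqslant R$. Some $g_i^{-1}g$ stabilises $\Omega$. It takes $\theta$ into the compact set $\bigcup_j g_j^{-1}C$, and its value under $\phi$ is uniformly close to $t$.

(3) The same argument, applied to the triples $(x,y,z)$ with $z\in U$ and using discreteness in place of (F), shows that $G_b$ acts approximately cocompactly on $U$. The action is also approximately proper. By Proposition~\ref{suspension}, the quotient $(U\times\R)/G_b$ is a closed orientable surface. Translation in $\R$ induces a flow on it without stationary points, so it is a torus.

Two commuting increasing homeomorphisms of a line which both have fixed points have a common fixed point. Since $\Z^2$ does not fix a triple, one of two generators of $G_b$ has no fixed point in $U$.
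\end{proof}

Consider the tree dual to such a lamination $\Ccl$, and subdivide the edges that are inverted by $G$. We obtain a finite graph of groups with edge groups $\Z^2$. A gap has infinitely many sides, which fall into finitely many orbits, so its stabiliser is not virtually $\Z^2$. At the new vertices the edge group has index $2$. Hence every edge group is proper in the adjacent vertex groups.

Bestvina--Feighn \cite{BF91} proved that the number of edges in such splittings of a finitely presented group over small subgroups is bounded. So there is a maximal $G$-invariant discrete lamination. We fix one, possibly empty, and call it $\Ccl$.

We also fix a gap $\Omega$ of $\Ccl$, with stabiliser $H$ and ideal boundary $K$. If $\Ccl=\emptyset$, then $H=G$ and $K=S^1$. In all cases $H$ is finitely generated, $K$ is perfect, and $H$ acts approximately cocompactly on $T(K)$. A \emph{$K$-chord} is a chord with both endpoints in $K$. The sides of $\Omega$ are the \emph{peripheral chords}, and the components of $S^1\sm K$ are the \emph{peripheral arcs}. Maximality of $\Ccl$ gives the following, since otherwise we could add $G$-translates of further leaves to $\Ccl$.
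\begin{enumerate}
\item[(M)] Every $H$-invariant discrete lamination by $K$-chords consists of peripheral chords.
\end{enumerate}

\begin{lemma}\label{peripheral}
Let $b=\{x,y\}$ be a peripheral chord, let $U$ be the component of $S^1\sm\{x,y\}$ meeting $K$, and let $u$ be as in Lemma~\ref{discrete}. Let $z\in U$. If $\alpha$ and $\beta$ are chords with endpoints in $\{x,y\}\cup\langle u\rangle z$, then $d(h\alpha,h\beta)$ is bounded as $h$ ranges over $H$.
\end{lemma}

\begin{proof}
Given $h$, choose $s\in G_b$ with $\phi(s)$ uniformly close to $\phi(h)$ and with $sz$ in a fixed compact subset of $U$. Since $s$ commutes with $u$, the distance $d(s\alpha,s\beta)$ is bounded independently of $h$. Now apply (Q1) to the elements $hs^{-1}$.
\end{proof}

\subsection{Stretched chords}
A chord $\{x,y\}$ \emph{separates} chords $\alpha$ and $\beta$ if the endpoints of $\alpha$ lie in one component of $S^1\sm\{x,y\}$ and those of $\beta$ lie in the other. Every non-peripheral $K$-chord separates some pair of $K$-chords.

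\begin{dfn}
For a sequence $(h_n)$ in $H$, let $\Lambda(h_n)$ be the set of non-peripheral $K$-chords $\ell$ such that $d(h_n\alpha,h_n\beta)\to\infty$ for all $K$-chords $\alpha,\beta$ separated by $\ell$.
\end{dfn}

By (Q1), the set $\Lambda(h_n)$ depends only on the sequence $(\phi(h_n))$, and only up to bounded error. Since $g\Lambda(h_n)=\Lambda(h_ng^{-1})$, it is therefore $H$-invariant. This is where the approximate kernel does the work of a normal subgroup.

\begin{lemma}\label{is lamination}
The set $\Lambda(h_n)$ is a lamination. None of its leaves ends in the closure of a peripheral arc.
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{peripheral}. A chord $\{x,z\}$ with $z\in K\cap U$ separates $\{u^{-2}z,u^{-1}z\}$ from $\{uz,u^2z\}$. By that lemma it does not lie in $\Lambda(h_n)$. This proves the second claim.

Suppose that two elements of $\Lambda(h_n)$ cross. Their endpoints cut out four open arcs, none of which is peripheral. Choose points $p_1,\dots,p_4\in K$ in these arcs, in cyclic order. Both pairs of opposite sides of the ideal quadrilateral with vertices $h_np_i$ then move arbitrarily far apart, which is impossible.

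Separation is an open condition, so a limit of elements of $\Lambda(h_n)$ lies in $\Lambda(h_n)$ unless it is peripheral. An element close to a peripheral chord $b$ would have its endpoints in $U$, near the two ends of $U$. It would then cross its image under $u$. So $\Lambda(h_n)$ is closed.
\end{proof}

\begin{lemma}\label{collapse}
Suppose that $h_n\in H$ converge pointwise on $K$ to a map $\psi$ taking at least three values. If $\psi(p)=\psi(q)$ for a non-peripheral $K$-chord $\{p,q\}$, then $\Lambda(h_n)\neq\emptyset$.
\end{lemma}

\begin{proof}
The maps $h_n$ preserve the cyclic order, so $E=\psi^{-1}(\psi(p))$ is an interval of $K$. It omits at least two points of $K$. Hence there is an open arc $J$, with distinct endpoints $x,y\in K$, such that $K\cap J\subseteq E\subseteq\overline J$.

Let $\alpha,\beta$ be $K$-chords separated by $\{x,y\}$, with $\alpha$ ending in $J$. Then $h_n\alpha$ shrinks to $\psi(p)$, while the endpoints of $h_n\beta$ converge to other points. So $d(h_n\alpha,h_n\beta)\to\infty$.

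It remains to check that $\{x,y\}$ is not peripheral. The arc $J$ is not peripheral, as $p,q\in\overline J$. If the opposite arc were peripheral, then $\psi(x),\psi(y),\psi(p)$ would be distinct. For $z\in K\cap J$ we would get $d(h_n\{x,y\},h_n\{z,uz\})\to\infty$, contradicting Lemma~\ref{peripheral}.
\end{proof}

\subsection{Basic laminations}
A lamination is \emph{basic} if it is a minimal non-empty $H$-invariant sublamination of some $\Lambda(h_n)$. A fixed compact set of chords meets every $H$-orbit of $K$-chords, so every non-empty $\Lambda(h_n)$ contains a basic lamination.

The non-isolated leaves of a basic lamination form a closed invariant subset, which is non-empty by (M). So no leaf is isolated. In particular, distinct gaps have disjoint closures in $\HH^2$.

\begin{lemma}\label{gaps}
Let $\Theta$ be a gap of a basic lamination. The set $\partial'\Theta$ of non-isolated points of $\partial\Theta$ is either empty or the closure of one peripheral arc.
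\end{lemma}

\begin{proof}
If $\partial\Theta$ meets a peripheral arc then it contains it, since no leaf ends there.

\emph{Step 1: there is $\varepsilon>0$ such that any two sides of a gap at distance less than $\varepsilon$ share an endpoint.}
Otherwise there are gaps with sides $\{p_n,q_n\}$ and $\{r_n,s_n\}$ whose distance tends to $0$, where $p_n,q_n,r_n,s_n$ are distinct and cyclically ordered. After translating by elements of some $H[R]$, we may assume that $(p_n,q_n,r_n)\to(p,q,r)\in T$. By (Q1) we then have $s_n\to p$. By (F), the gap and both sides are constant along a subsequence. This gives $s_n=p_n$, a contradiction.

\emph{Step 2: $\partial'\Theta$ is not a single point.}
Suppose that $\partial'\Theta=\{x\}$, so that $\partial\Theta\subseteq K$. Apply Lemma~\ref{zoom} with $x_n,y\in\partial\Theta$. By (F), we may assume that $a_n\Theta$ is a fixed gap $\Theta_0$. Then $\partial'\Theta_0=\{x'\}$. But two distinct points of $\partial\Theta\sm\{x\}$ have images converging to $y'\neq x'$, so $y'\in\partial'\Theta_0$. This is a contradiction.

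\emph{Step 3.}
Let $\mathcal B$ be the set of chords spanning the components of $S^1\sm\partial'\Theta$, over all gaps $\Theta$ with $\partial'\Theta\neq\emptyset$. This is an $H$-invariant set of disjoint $K$-chords. We claim that it is discrete.

Suppose that distinct $\ell_n\in\mathcal B$, coming from gaps $\Theta_n$, converge to $\{x,y\}$. Each gap accounts for finitely many terms, so we may take the $\Theta_n$ distinct. By (F), the sets $\partial\Theta_n$ converge to $\{x,y\}$. So $\Theta_n$ has two sides converging to $\{x,y\}$. By Step 1 they eventually share an endpoint, say near $x$. That endpoint is then the only point of $\partial\Theta_n$ near $x$, whereas $\ell_n$ ends at a non-isolated point there. This proves the claim.

By (M), all chords in $\mathcal B$ are peripheral. Now let $\partial'\Theta\neq\emptyset$. The sides of $\Theta$ are not peripheral, so some component of $S^1\sm\partial'\Theta$ meets $K$. This component must be $S^1\sm\overline W$ for a peripheral arc $W$. Thus $\partial'\Theta$ lies in $\overline W$ and contains its endpoints. No leaf ends in $\overline W$, so $\partial'\Theta=\overline W$.
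\end{proof}

\begin{lemma}\label{periodic}
Let $\{x,y\}$ be a side of a gap $\Theta$ of a basic lamination. There are $f\in H$ with $\phi(f)>0$ and a third point $w\in K\cap\partial\Theta$ such that $f$ fixes $x$, $y$ and $w$. Moreover, $\Lambda(f^n)$ and $\Lambda(f^{-n})$ are non-empty.
\end{lemma}

\begin{proof}
By Lemmata~\ref{is lamination} and~\ref{gaps}, the point $y$ is isolated in $\partial\Theta$. So there is a second side $\{y,w\}$. By (F), only finitely many $H$-translates of $(x,y,w)$ lie in a given compact subset of $T$. Approximate cocompactness now gives two elements with widely different values of $\phi$ that agree on this triple. This yields $f$.

If $f$ acted trivially on $K$, then every element of $H$ would act on $K$ like an element of a fixed $H[R]$. All the sets $\Lambda(h_n)$ would then be empty by (Q1). So $f$ moves some $z\in K$. Each of the sequences $(f^n)$ and $(f^{-n})$ converges pointwise to a map that fixes $x,y,w$ and identifies $z$, $fz$ and $f^2z$. Peripheral chords do not share endpoints, so Lemma~\ref{collapse} applies.
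\end{proof}

\begin{prop}\label{two laminations}
Suppose that basic laminations exist and that each of them has a gap. Then there are basic laminations $\Lambda^+$ and $\Lambda^-$ such that
\begin{enumerate}
\item $\Lambda^\pm\subseteq\Lambda(h_n)$ whenever $\phi(h_n)\to\pm\infty$;
\item no leaf of $\Lambda^+$ shares an endpoint with a leaf of $\Lambda^-$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $f$ from Lemma~\ref{periodic} and choose basic laminations $\Lambda^\pm\subseteq\Lambda(f^{\pm n})$. If $\phi(h_n)\to\pm\infty$, then $\phi(h_n)$ is at bounded distance from $\phi(f^{\pm k_n})$ for some $k_n\to\infty$. This gives (1).

If (2) fails, then $\Lambda^+$ and $\Lambda^-$ share a leaf by Lemma~\ref{zoom}. By minimality they are then the same lamination $\Lambda$. Let $\ell=\{x,y\}$ be a side of a gap $\Theta$ of $\Lambda$, spanning the component $V$ of $S^1\sm\partial\Theta$. Lemma~\ref{periodic} gives $g$ with $\phi(g)\neq0$ fixing $x$, $y$ and a point $w\in K\sm\overline V$. By (1), we have $\Lambda\subseteq\Lambda(g^n)\cap\Lambda(g^{-n})$. The leaf $\ell$ is a limit of other leaves with endpoints in $\overline V$.

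Suppose first that $g$ fixes some $z\in V$. Neither $x$ nor $y$ is an endpoint of a peripheral arc, so there are $p,q\in K\cap V$ on opposite sides of $z$. A leaf close to $\ell$ and different from it separates $\{p,q\}$ from $\{w,x\}$ or from $\{w,y\}$. These last two chords are fixed by $g$. Hence $g^n\{p,q\}$ leaves every compact set as $n\to\pm\infty$. So $g^np\to z$ in both directions, which is impossible for a monotone orbit.

Thus $g$ has no fixed point in $V$. A leaf close to $\ell$ with both endpoints in $V$ would cross its image under $g$. So, after possibly exchanging $x$ and $y$, there is a leaf $\{x,p_0\}$ with $p_0\in V$. Replacing $g$ by $g^{-1}$ if necessary, we have $p_k=g^kp_0\to y$. The leaf $\{x,p_2\}$ separates $\{p_0,p_1\}$ from $\{w,y\}$, and so
\[
d(\{p_k,p_{k+1}\},\{w,y\})\to\infty.
\]
In a coordinate with $x=0$, $y=\infty$ and $V=(0,\infty)$, this says that $p_{k+1}/p_k\to1$.

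Choose $a_k\in H[R]$ taking $(x,p_k,y)$ into a compact subset of $T$. By (Q2), the maps $z\mapsto a_k(p_kz)$ subconverge uniformly to a homeomorphism $\eta$. Every $r>0$ is a limit of ratios $p_{j(k)}/p_k$. Hence $\Lambda$ contains all the chords $\{\eta(0),\eta(r)\}$ with $r>0$. They fill an open subset of $\HH^2$, so they are not limits of sides of gaps. But sides of gaps are dense in $\Lambda$ by minimality. This contradiction proves (2).
\end{proof}

\section{Wall's conjecture for quasi-fibred groups}

We keep the notation of Section~\ref{sec laminations}. We say that $\Omega$ is \emph{realised} if $H$ acts properly discontinuously and cocompactly on a contractible $3$-manifold whose boundary components are planes, in $H$-equivariant bijection with the sides of $\Omega$. Such an action is free, as $H$ is torsion-free.

\subsection{Seifert pieces}
We use two results on groups of orientation-preserving homeomorphisms of the circle. A discrete convergence group is conjugate to a Fuchsian group \cite{CJ94,Gab92}. A uniformly quasisymmetric group is conjugate into $\mathrm{PSL}_2(\R)$ \cite{Mar06}. For basic facts on convergence groups we refer to \cite{Bow99}.

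\begin{prop}\label{seifert}
If there is no basic lamination, then $\Omega$ is realised.
\end{prop}

\begin{proof}
All the sets $\Lambda(h_n)$ are empty. Fix $\theta_0\in T(K)$, no two points of which span a peripheral chord. By Helly's selection theorem, every sequence in $H$ has a subsequence converging pointwise on $K$. We claim that
\begin{equation}\label{injective}
\text{every pointwise limit taking at least three values is injective.}
\end{equation}
Let $h_n\to\psi$ be such a limit. By Lemma~\ref{collapse}, the triples $h_n\theta_0$ converge in $T$. Given $\theta\in T(K)$, choose $a_n\in H[R]$ with $a_nh_n\theta$ in a compact set. By the same lemma, $a_nh_n\theta_0$ converges in $T$ along a subsequence. Along it the $a_n$ range over a finite set, by approximate properness. So $h_n\theta$ stays in a compact set, and $\psi$ is injective on $\theta$. This proves \eqref{injective}.

Suppose that $\Ccl=\emptyset$. If $G$ is not uniformly quasisymmetric, there are $g_n\in G$ and quadruples $q_n$ of fixed cross-ratio such that the cross-ratios of $g_nq_n$ degenerate. Multiply $g_n$ on both sides by elements of some $G[R]$, and translate $q_n$ accordingly. We may then assume that $q_n$ converges to a quadruple of distinct points, that $g_n\theta_0$ converges in $T$, and that $g_n$ converges pointwise. Along a subsequence, $g_n$ shrinks one of the four arcs cut out by $q_n$ to a point. This contradicts \eqref{injective}.

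So after a conjugation $G$ acts by isometries on $\HH^2$. This action is approximately proper and approximately cocompact, because the action on $T$ is. We conclude by Proposition~\ref{suspension}.

Now suppose that $\Ccl\neq\emptyset$. Choose a pointwise convergent sequence $(h_n)$ in $H$ with $\phi(h_n)\to\infty$ and with $h_n\theta_0$ in a compact set. Let $b,b'$ be distinct peripheral chords. By \eqref{injective} and discreteness of $\Ccl$, the maps $h_n$ are eventually constant on the endpoints of $b$ and $b'$. So some $f\neq1$ fixes these four points. Applying \eqref{injective} to $(f^n)$ shows that $f$ acts trivially on $K$.

The kernel $Z$ of the action of $H$ on $K$ is therefore infinite cyclic, and $\phi|_Z\neq0$. It follows that $\Gamma=H/Z$ acts properly discontinuously and cocompactly on $T(K)$, that is, as a uniform convergence group. In particular, every point of $K$ is a limit point, and every element of infinite order has exactly two fixed points in $K$.

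Collapse the closure of each peripheral arc to a point. On the resulting circle $\Gamma$ is a convergence group with full limit set. Being finitely generated, it is conjugate to a lattice in $\mathrm{PSL}_2(\R)$. An element of infinite order is parabolic exactly when its fixed points in $K$ span a peripheral chord. Every peripheral chord arises in this way, since $G_b/Z$ has elements of infinite order. Let $P$ be $\HH^2$ with an invariant family of open horoballs removed, one at each parabolic point, with disjoint closures. Then $H$ acts approximately properly and approximately cocompactly on $P$, and $P\times\R$ realises $\Omega$.
\end{proof}

\subsection{Pseudo-Anosov pieces}

\begin{prop}\label{plane}
Under the hypotheses of Proposition~\ref{two laminations}, the group $H$ acts approximately properly on a space homeomorphic to $\R^2$.
\end{prop}

\begin{proof}
A \emph{plaque} of $\Lambda^\pm$ is either the closure of a gap, or a leaf that is not a side of a gap. For each sign, the plaques partition $\HH^2$ into closed convex sets. Two points lie in different plaques exactly when they lie strictly on opposite sides of a leaf, which is an open condition. A \emph{cell} is a non-empty intersection of a plaque of $\Lambda^+$ with a plaque of $\Lambda^-$. The cells are closed and convex, and they are the classes of a closed equivalence relation on $\HH^2$.

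For each peripheral arc $W$, the half-plane over $W$ lies in a cell $E_W$. By Lemma~\ref{gaps}, an ideal point of a plaque is an endpoint of a leaf, or lies in the closure of the unique peripheral arc contained in the ideal boundary of that plaque. By Lemma~\ref{is lamination} and Proposition~\ref{two laminations}(2), the ideal boundary of $E_W$ is therefore $\overline W$, and all other cells are compact.

The family $(E_W)$ is locally finite. Otherwise, geodesic rays contained in distinct cells $E_W$ would converge to a ray. This ray lies in a single cell. It meets no gap of $\Lambda^+$ or $\Lambda^-$, since distinct $E_W$ lie in distinct plaques of each sign. So it lies in a leaf of each lamination, which is impossible.

The frontier of each $E_W$ is a single properly embedded line. Hence $Y=\HH^2\sm\bigcup_W E_W$ is open, connected and simply connected. It is partitioned into compact convex cells. The partition is upper semicontinuous, because the relation is closed and the cells are compact and connected. Moore's theorem \cite{Moo25} states that the quotient of the plane by an upper semicontinuous decomposition into non-separating continua is a plane. So the quotient $P$ of $Y$ is a plane, and the map $Y\to P$ is proper.

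Let $Q$ be the space of crossing pairs $(\ell^+,\ell^-)\in\Lambda^+\times\Lambda^-$. The laminations have no common leaf, so taking intersection points identifies $Q$ with the closed set of points of $\HH^2$ lying on leaves of both. The group $H$ acts on $Q$ through its action on $S^1$. This action is approximately proper, as a crossing pair has four distinct endpoints.

Two leaves of $\Lambda^\pm$ lie in the same plaque exactly when they are equal or are sides of the same gap. This relation is $H$-invariant, and $H$ permutes the gaps that contain peripheral chords. So $H$ preserves $Q\cap Y$ and its partition by cells.

Plaques have no extreme points, so an extreme point of a compact cell lies in no gap of either lamination. Thus every compact cell meets $Q$. The map $Q\cap Y\to P$ is therefore proper and surjective, and hence a quotient map. The action of $H$ descends to $P$, where it remains approximately proper.
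\end{proof}

\begin{prop}\label{pA}
Under the hypotheses of Proposition~\ref{two laminations}, the gap $\Omega$ is realised.
\end{prop}

\begin{proof}
By Propositions~\ref{plane} and~\ref{suspension}, the group $H$ acts freely and properly discontinuously on $\R^3$. If $\Ccl=\emptyset$, then the quotient is closed since $\Hrm_3(G;\F_2)\neq0$, and we are done.

Otherwise we have to identify the boundary. Let $X$ be the $H$-set of peripheral chords. When a $\PD_3$ group splits over $\PD_2$ subgroups that are proper in the vertex groups, each vertex group forms a $\PD_3$ pair with its incident edge groups; see \cite[Section 8]{BE78} and \cite[Section V.8]{DD89}. It follows from \cite{BE78} that $H$ is a duality group of dimension $2$, hence one-ended, that $\chi(H)=0$, and that
\[
\Delta:=\Hrm^2(H;\F_2H)\cong\ker(\F_2[X]\to\F_2).
\]

By Scott's core theorem \cite{Sco73}, we have $H=\pi_1N$ for a compact $3$-manifold $N$. Cap off any boundary spheres. Since $H$ is torsion-free and one-ended, $N$ is aspherical and has incompressible boundary. The boundary is non-empty as $H$ has dimension $2$, and it consists of tori and Klein bottles as $\chi(N)=0$. Let $X'$ be the set of boundary components of the universal cover. Poincar\'e--Lefschetz duality gives $\Delta\cong\ker(\F_2[X']\to\F_2)$. We need to show that $X\cong X'$ as $H$-sets.

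Suppose that $g\neq1$ stabilises distinct $b,b'\in X$. It fixes their endpoints, so we may assume that $\phi(g)>0$. By Lemma~\ref{gaps}, the chords $b$ and $b'$ lie in different gaps of $\Lambda^+$. So a leaf of $\Lambda^+\subseteq\Lambda(g^n)$ separates them, although $d(g^nb,g^nb')$ is constant. Hence a non-trivial element fixes at most one point of $X$. As $H$ is torsion-free, such an element fixes no non-zero vector of $\Delta$. It therefore fixes at most one point of $X'$ as well.

Let $L\leqslant H$ be isomorphic to $\Z^2$. By the above, either $L$ fixes one point of $X$ and acts freely on the rest, or it acts freely on $X$. In the first case $\Delta$ is a free $\F_2L$-module, so $\Hrm_1(L;\Delta)=0$. In the second case $\Hrm_1(L;\Delta)\cong\Hrm_2(L;\F_2)\neq0$. The same dichotomy holds for $X'$. So $L$ fixes a point of $X$ if and only if it fixes a point of $X'$, and these points are unique. All point stabilisers in $X$ and $X'$ are virtually $\Z^2$. Matching the fixed points thus gives an equivariant bijection $X\to X'$.
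\end{proof}

\subsection{Assembling the pieces}\label{sec proof}
We use the following known fact: a $\PD_3$ group that is virtually the fundamental group of a closed aspherical $3$-manifold is itself such a group. By geometrisation, an orientable such manifold is hyperbolic, Seifert fibred or Haken. The three cases are covered by Mostow rigidity, by \cite{Bow04} and by \cite{Zim82}, respectively.

\begin{proof}[Proof of Theorem~\ref{main}\eqref{main wall}]
If the quasi-fibring $\phi$ is a homomorphism, then $\pm\phi$ lie in the BNS invariant of $G$. This invariant is open, so $G$ maps onto $\Z$ with finitely generated kernel \cite{BNS87}, and Theorem~\ref{classical} applies.

Otherwise, by Theorem~\ref{HT}, we may assume that $\aker(\phi)$ is coarsely equivalent to $\HH^2$. The conclusions of Proposition~\ref{circle} pass to finite-index subgroups. So we may assume that $G$ preserves the orientation of $S^1$, and we are in the setting of Section~\ref{sec laminations}.

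Suppose that, for some gap of $\Ccl$, a basic lamination $\Lambda$ has no gaps. Then $\Ccl=\emptyset$, and $\Lambda$ is a foliation of $\HH^2$ by geodesics. Its leaf space is a Hausdorff simply connected $1$-manifold, and so is a line. The space of oriented leaves consists of two lines. A subgroup $G_0$ of index at most $2$ preserves one of them, say $\Lambda_0$. The positively ordered triples $(x,y,z)$ with $(x,y)\in\Lambda_0$ form a plane, on which $G_0$ acts approximately properly. By Proposition~\ref{suspension}, the group $G_0$ acts freely and properly discontinuously on $\R^3$. The quotient is closed, as $G_0$ is a $\PD_3$ group, and we are done.

In the remaining case every gap of $\Ccl$ is realised, by Propositions~\ref{seifert} and~\ref{pA}. Consider the graph of groups dual to $\Ccl$. A vertex group coming from a gap is the fundamental group of a compact aspherical $3$-manifold, whose boundary tori carry the incident edge groups. A vertex group coming from an inverted leaf is torsion-free and contains its edge group $\Z^2$ with index $2$. It is realised by a twisted interval bundle over the torus or the Klein bottle.

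Every automorphism of $\Z^2$ is induced by a homeomorphism of the torus. We can therefore glue these manifolds as prescribed by the graph of groups. The result is a closed aspherical $3$-manifold with fundamental group $G$.
\end{proof}

\section{Examples}

\begin{ex}
By \cite{CL26}, the fundamental group of a closed hyperbolic $3$-manifold admits a quasi-fibring exactly when the manifold carries a pseudo-Anosov flow without perfect fits. The manifold need not fibre, so Theorem~\ref{main} cannot produce a surface bundle in general.
\end{ex}

\begin{ex}\label{centre}
Suppose that $z\in G$ is central and $\phi(z)\neq0$. Then $\phi$ is a quasi-fibring. Indeed, take a path between two points of $G[R]$, with $R$ large, and move each of its vertices into $G[R]$ by a power of $z$. Consecutive exponents differ by a bounded amount, so consecutive vertices stay uniformly close. This applies to every orientable circle bundle over a closed orientable hyperbolic surface: its Euler class is bounded, and so some homogeneous quasimorphism is non-zero on the fibre.
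\end{ex}

\begin{ex}\label{graph}
Let $M$ be a closed graph manifold with non-trivial JSJ decomposition, all of whose pieces are products of a circle with an orientable hyperbolic surface. We show that $G=\pi_1M$ admits a quasi-fibring.

The vertex stabilisers of the Bass--Serre tree have the form $G_v=F_v\times\langle z_v\rangle$, where $F_v$ is free and the fibres $z_v$ are chosen equivariantly. For an edge $e$ joining $v$ and $w$, the elements $z_v,z_w$ are independent in $G_e\cong\Z^2$. Let $\chi_e\colon G_e\to\R$ be the homomorphism sending both to $1$. Linear combinations of homogenised Brooks quasimorphisms take any prescribed values on the boundary curves of a hyperbolic surface; see \cite{Cal09}. So there is an equivariant family of homogeneous quasimorphisms $\phi_v\colon G_v\to\R$ restricting to $\chi_e$ on each incident edge group. We combine them by the averaging method of \cite{BBF14}.

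Let $E$ be a free $G$-set with an equivariant map to the edge set that is bijective on orbits. Let $E_v$ be the part lying over the edges at $v$, and pick a $G_v$-equivariant map $\tau\colon E_v\to G_v$. For $p,q\in E_v$ over edges $e,e'$, the function
\[
(s,s')\mapsto\phi_v\big(\tau(sp)^{-1}\tau(s'q)\big)+\chi_e(s)-\chi_{e'}(s')
\]
on $G_e\times G_{e'}$ is uniformly close to $\phi_v(\tau(p)^{-1}\tau(q))$. Average it using invariant means on the two factors, and antisymmetrise in $p$ and $q$, making all choices equivariantly. We obtain a $G$-invariant antisymmetric function $\delta(p,q)$. It has uniformly bounded coboundary on each $E_v$, and satisfies
\[
\delta(p,s'q)=\delta(p,q)+\chi_{e'}(s').
\]

Extend $\delta$ to $E\times E$ by summing along edge paths without backtracking, choosing a point of $E$ over each intermediate edge. By the last formula, the sum does not depend on these choices. The coboundary is still bounded, since only the centre of a tripod contributes. So $g\mapsto\delta(p,gp)$ is a quasimorphism. Its homogenisation $\phi$ is independent of $p$ and restricts to $\chi_e$ on every $G_e$. In particular, $\phi(z_v)=1$ for all $v$.

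Fix a finite subtree $S$ containing an edge from every orbit, and put $Y_v=\{g\in G : v\in gS\}$. These sets cover $G$ and are uniformly coarsely connected. Left multiplication by $z_v$ preserves $Y_v$ and moves its points by a uniformly bounded amount. As in Example~\ref{centre}, for large $R$ the sets $Y_v\cap G[R]$ are uniformly coarsely connected. For adjacent $v$ and $w$, the set $Y_v\cap Y_w$ is non-empty and $z_v$-invariant, so it meets $G[R]$. Hence $\phi$ is a quasi-fibring.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{main}\eqref{main iff}]
By geometrisation and the virtual fibring theorems \cite{Ago13,PW18}, every closed aspherical $3$-manifold has a finite cover that either fibres over the circle, or is as in Example~\ref{centre} or Example~\ref{graph}; see \cite{AFW15}. So its fundamental group virtually admits a quasi-fibring. The converse follows from \eqref{main wall} and the fact recalled at the start of Subsection~\ref{sec proof}.
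\end{proof}

\end{document}
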